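\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newenvironment{pf}[1][Proof]{\par{\it #1:}\quad}{\hfill$\Box$ \vskip 12pt}

\newcommand{\Real}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Orb}{\mathcal O}
\newcommand{\wt}{\widetilde}
\newcommand{\med}{\operatorname{med}}

\begin{document}

\title{Laminar hyperbolic 3-manifolds without genuine laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For odd $q\ge5$, the $(2q-2)/q$ filling of the sister of the figure-eight knot complement is a closed hyperbolic 3-manifold with an Anosov flow but without a genuine lamination. This gives a negative answer to a question of Calegari. These manifolds have no quasigeodesic flow and no pseudo-Anosov flow without perfect fits.
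\end{abstract}
\maketitle

%------------------------------------------------------------------
\section{Introduction}

The essential laminations of Gabai and Oertel \cite{GO} come in two kinds. If every complementary region is an $I$-bundle, the lamination is a foliation split open along some of its leaves. Otherwise it is called \emph{genuine}. Gabai and Kazez \cite{GK} proved that a closed atoroidal 3-manifold with a genuine lamination has word hyperbolic fundamental group. In an atoroidal manifold, a foliation can often be promoted to a genuine lamination. Calegari \cite{C1} and Fenley \cite{F2} did this for co-orientable $\Real$-covered foliations. Calegari \cite{C3} then did it for all co-orientable taut foliations, except possibly Anosov foliations with two-sided branching. In his problem list \cite[\S10.2]{C2}, he asks whether an atoroidal 3-manifold with an essential lamination always has a lamination, necessarily genuine, with quasigeodesic leaves. We show that it need not have any genuine lamination.

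Let $X$ be the once-punctured torus bundle with monodromy
$\psi=\left(\begin{smallmatrix}-3&-1\\1&0\end{smallmatrix}\right)$,
the sister of the figure-eight knot complement. We use the peripheral basis $\gamma,\tau$ of \cite{F3}. Here $\gamma$ bounds the fiber, and the closed orbits of the suspension flow on $\partial X$ represent $\delta=\gamma\tau^2$. Let $X(p/q)$ be the filling which kills $\tau^p\gamma^q$. It has a Reebless foliation if $p/q<1$ \cite{Ha}. The suspended stable lamination is essential in it if $|p-2q|\ge2$, and genuine if $|p-2q|\ge3$. Roberts, Shareshian and Stein \cite{RSS} found the first hyperbolic manifolds without Reebless foliations among fillings of such bundles, with $p$ odd. For the analogous bundles of trace at most $-4$, Fenley \cite{F3} showed that the fillings with $|p-2q|=1$ have no essential lamination. Our examples have $|p-2q|=2$. Throughout, $q\ge5$ is odd and
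$$M_q=X\bigl((2q-2)/q\bigr),\qquad G=\pi_1(M_q).$$

\begin{thm}[\textbf{Main Theorem}]\label{thm:main}
The manifolds $M_q$ are closed, hyperbolic and pairwise distinct. Each carries an Anosov flow, and hence a taut foliation. If $\lambda$ is any essential lamination in $M_q$, then among any three leaves of its lift to $\mathbb H^3$, one separates the other two. Consequently $\lambda$ is not genuine, and none of its leaves is quasigeodesic.
\end{thm}

The foliation comes from a known construction.

\begin{lem}\label{lem:flow}
$M_q$ carries a transitive, skew $\Real$-covered Anosov flow $\Phi$. The core of the filling is a closed orbit, and on its complement $\Phi$ is the suspension flow.
\end{lem}

\begin{pf}
The filling curve is $\gamma\delta^{q-1}$, which meets $\delta$ twice, as $\gamma$ does. So Fried surgery \cite{Fr} on the suspension of $\psi$ gives a transitive topological Anosov flow on $M_q$. It is orbit equivalent to a smooth one by \cite{Sh}. The double cover of $X$ with monodromy $\psi^2$ extends to a double cover of $M_q$, in which the stable and unstable foliations are orientable. There the fiber is a Birkhoff section with one boundary component, so it is a positive or a negative section. An Anosov flow with such a section is skew $\Real$-covered \cite[Theorem A]{ABM}; see also \cite{F1}.
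\end{pf}

By \cite{C1,F2}, this double cover does contain genuine laminations. So they need not descend from a double cover, and co-orientability cannot be dropped from the theorems quoted above. The remark in \cite[\S10.2]{C2} that every atoroidal laminar manifold contains a genuine lamination needs the same qualification.

The Main Theorem is deduced from the following statement. Trees are defined in Section \ref{sec:action}; they carry no invariant metric or orientation.

\begin{thm}\label{thm:tree}
If $G$ acts on a tree without a fixed point, then it preserves a line. It has no such action on a simplicial tree.
\end{thm}

Our method is modeled on Jun's study \cite{J} of surgeries on the $(-2,3,7)$-pretzel knot, which builds on \cite{RSS}. Jun writes the peripheral elements as powers of one element $\kappa$, and tests a relation of the form $a^3\kappa^ia^3=\kappa^ja^2\kappa^j$ against the possible positions of points in the leaf space. Our group has the similar relation $a\kappa^2a=\kappa^qa^2\kappa^q$. Jun's argument uses an invariant orientation, which we do not have. We order points instead by their position relative to a point or end fixed by $\kappa$, and we record positions by quadrilateral types in the two tetrahedra of the Floyd--Hatcher triangulation \cite{FH}. This is an order-theoretic version of Tollefson's matching equations \cite{To}. In \cite{J,RSS,F3} every case ends in a contradiction. Here exactly one survives, and we identify it with the action on the leaf space of $\Phi$.

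There is also a consequence for flows.

\begin{cor}\label{cor:flow}
Every pseudo-Anosov flow on $M_q$ is a skew $\Real$-covered Anosov flow. Thus $M_q$ has no pseudo-Anosov flow without perfect fits, and no quasigeodesic flow.
\end{cor}

Calegari \cite{C4} showed that the Weeks manifold has no quasigeodesic flow. By the theorem of Frankel and Landry \cite{FL}, neither do the manifolds of \cite{F3}. But these manifolds have no pseudo-Anosov flow at all \cite{CD,F3}. To our knowledge, the $M_q$ are the first closed hyperbolic manifolds shown to have a pseudo-Anosov flow but no quasigeodesic one, or none without perfect fits.

Section \ref{sec:group} gives a presentation of $G$ and two of its symmetries. Section \ref{sec:action} concerns trees and the leaf spaces of laminations, and Section \ref{sec:real} concerns the flow $\Phi$. The case analysis is carried out in Section \ref{sec:fix}. The results stated above are proved in Section \ref{sec:line}.

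%------------------------------------------------------------------
\section{Fundamental group}\label{sec:group}

We start from the presentation in \cite[\S2]{F3},
$$\pi_1(X)=\langle \alpha,\beta,\tau\mid \tau^{-1}\alpha\tau=\gamma\beta\alpha^{-3},\ \tau^{-1}\beta\tau=\alpha^{-1}\rangle,
\qquad\gamma=\alpha\beta\alpha^{-1}\beta^{-1}.$$
The elements $\gamma$ and $\tau$ commute. Put
$$a=\alpha^{-1}\tau^{-1},\qquad b=a^2,\qquad m=\tau,\qquad n=\delta=\tau\gamma\tau .$$
Then
\begin{equation}\label{eqn:ab}
\alpha^{-1}=am,\qquad \beta=ma,\qquad \alpha\beta^{-1}=m^{-1}b^{-1}m^{-1}.
\end{equation}
The definition of $n$ and the first relation become, respectively,
\begin{equation}\label{eqn:rel}
ana=mbm,\qquad bmambmn=1.
\end{equation}
Together with $mn=nm$, these present $\pi_1(X)$. The filling adds the relation $m^2=n^q$. So $\kappa=mn^{(1-q)/2}$ satisfies $m=\kappa^q$ and $n=\kappa^2$. It represents the core of the filling, and
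$$G=\langle a,\kappa\mid a\kappa^2a=\kappa^qa^2\kappa^q,\ \ a^2\kappa^qa\kappa^qa^2\kappa^{q+2}=1\rangle .$$
Abelianizing gives
\begin{equation}\label{eqn:H1}
|H_1(M_q)|=10(q-1).
\end{equation}

More generally, call $(a,m,n)$ an \emph{$r$-triple} if $mn=nm$, $m^2=n^r$, and (\ref{eqn:rel}) holds with $b=a^2$. For any such triple put $g=(bm)^{-1}$. The first relation gives $bna=ambm$, so the second reads $bmbnan=1$. Hence
\begin{equation}\label{eqn:more}
bna=ambm=gn^{-1},\qquad bmb=n^{-1}a^{-1}n^{-1},\qquad anb=n^{-1}b^{-1}m^{-1}.
\end{equation}

\begin{lem}\label{lem:sym}
Let $(a,m,n)$ be an $r$-triple.
\begin{enumerate}
\item $(a^{-1},m^{-1},n^{-1})$ is an $r$-triple. In particular, $a\mapsto a^{-1}$, $\kappa\mapsto\kappa^{-1}$ defines an involution $\iota$ of $G$.
\item $(a_*,m_*,n)=(bm,m^{-1}n,n)$ is a $(2-r)$-triple.
\end{enumerate}
\end{lem}

\begin{pf}
The words $ana$, $mbm$ and $bmamb$ are palindromes, and $m$ commutes with $n$. This gives (1).

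For (2), clearly $m_*^2=n^{2-r}$. Put $b_*=a_*^2$. By (\ref{eqn:more}) we have $b_*m_*=n^{-1}a^{-1}$, so $m_*b_*m_*=m^{-1}a^{-1}$. A cyclic permutation of the second relation in (\ref{eqn:rel}) gives $a_*na_*=bmnbm=m^{-1}a^{-1}$ as well. Finally,
$$(b_*m_*)(a_*m_*)(b_*m_*)n=(n^{-1}a^{-1})(bn)(n^{-1}a^{-1})n=1.$$
\end{pf}

%------------------------------------------------------------------
\section{Group action on the leaf space}\label{sec:action}

All groups act on the left. A \emph{tree} is a set $T$ in which any two points $x,y$ span a \emph{segment} $[x,y]=[y,x]$. This is a subset with a dense and complete linear order, whose extreme points are $x$ and $y$. We require that a closed subinterval of a segment be the segment spanned by its endpoints. We also require that any three points have a \emph{median} $c=\med(x,y,z)$, with
$$[x,y]\cap[x,z]=[x,c],\qquad [y,z]=[y,c]\cup[c,z].$$
Actions are assumed to preserve segments. Simplicial trees and $\Real$-trees are examples. A \emph{subtree} is a nonempty subset which contains the segment between any two of its points. A \emph{line} is a subtree which is an increasing union of segments and has no endpoint.

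Points $y,z\ne x$ lie in the same \emph{direction} at $x$ if $x\notin[y,z]$. If $x_{i-1}$ and $x_{i+1}$ lie in different directions at $x_i$ for $0<i<k$, then $x_0,\dots,x_k$ lie in this order on $[x_0,x_k]$.

An \emph{end} is a class of rays contained in no segment, two rays being equivalent if they share a subray. Let $\overline T$ be the union of $T$ and its ends. Segments and medians extend to $\overline T$, and the median of three points is an end only if two of the points are that end.

For four points $p,p',z,z'$ of $\overline T$, either the four medians coincide, or the points split into two pairs in a unique way. We write the splitting as $pz\,|\,p'z'$ when
$$\med(p,z,p')=\med(p,z,z')\ \ne\ \med(p',z',p)=\med(p',z',z).$$
In that case $\med(p,p',z)$ comes strictly before $\med(p,p',z')$ on the way from $p$ to $p'$.

The next lemma is standard; compare \cite{F3,RSS}.

\begin{lem}\label{lem:axis}
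An automorphism $h$ of a tree either fixes a point, or translates along a line which joins two ends.
\end{lem}

\begin{pf}
Suppose $h$ fixes no point. Choose $x$, and let $y=\med(h^{-1}x,x,hx)$. Both $y$ and $hy$ lie on $[x,hx]$. If $hy\in[x,y]$, then $h$ maps $[x,y]$ into $[x,hx]$ reversing the order, and it has a fixed point there. So $hy$ lies strictly beyond $y$, and the segments $h^i[y,hy]$ fit together to form a line. If either half of this line lay in a segment, its limit point would be fixed.
\end{pf}

Now let $\lambda$ be an essential lamination in a closed orientable 3-manifold $M$, and let $\wt\lambda$ be its lift to $\wt M$. We use two facts from \cite{GO}. First, the leaves of $\wt\lambda$ are properly embedded planes in $\wt M\cong\Real^3$. So the complement of a leaf has two components, its \emph{sides}. Second, $\lambda$ is covered by finitely many flow boxes whose lifts meet each leaf of $\wt\lambda$ in at most one plaque.

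The leaves of $\wt\lambda$ embed equivariantly in a tree $T_\lambda$ with the following properties.
\begin{itemize}
\item A leaf $F$ separates $F'$ from $F''$ if and only if it is an interior point of $[F',F'']$.
\item Every point of $T_\lambda$ lies on a segment between two leaves.
\end{itemize}
This is a version of the leaf space of \cite{GO,F3}. Formally, the separation relation makes the set of leaves a pretree, and a pretree embeds canonically in a complete median pretree \cite[\S3]{Bo}. We insert an interval between each pair of adjacent points of the latter, and take the union of the segments between leaves.

\begin{lem}\label{lem:side}
Suppose $M$ is not Haken. If $H$ is a side of a leaf $F$ of $\wt\lambda$, then the translates of $H$ cover $\wt M$.
\end{lem}

\begin{pf}
Suppose the union $U$ of the translates is not $\wt M$, and take $x$ in its frontier. Then $x\notin U$, and $x$ is a limit of points of translates $h_iF$. So $x$ lies on a leaf $F_0$.

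Since $M$ is not Haken, the image of $F_0$ in $M$ is not compact. It therefore meets some flow box in infinitely many plaques. So in some lifted box, a plaque of $F_0$ lies between plaques of two translates $F_1,F_2$ of $F_0$. For large $i$ the leaf $h_iF$ follows $F_0$ to this box, and crosses it between $F_1$ and $F_2$. It crosses only once, so one of $F_1,F_2$ lies in $h_iH$. Since $U$ is invariant, $F_0\subset U$. This contradicts $x\notin U$.
\end{pf}

\begin{prop}\label{prop:minimal}
If $M$ is not Haken, then $T_\lambda$ has no proper invariant subtree.
\end{prop}

\begin{pf}
Let $Y$ be an invariant subtree, and $H$ a side of a leaf $F$. By Lemma \ref{lem:side}, $H$ contains leaves. They all lie in one direction $D$ at $F$. We claim that $D$ meets $Y$.

Suppose not. Then no two translates of $D$ cover $T_\lambda$, so any two translates of $H$ are nested or disjoint. These open sets cover the connected space $\wt M$. Hence any two points, and so any two leaves, lie in a common translate of $H$. It follows that the translates of $D$ cover $T_\lambda$. This is absurd, since they all miss $Y$.

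Applying the claim to both sides of $F$ gives $F\in Y$. So $Y$ contains every leaf, and $Y=T_\lambda$.
\end{pf}

%------------------------------------------------------------------
\section{The $\Real$-covered flow}\label{sec:real}

We recall some facts about skew flows from \cite{Ba,F1}; see also \cite{BM}. The orbit space of the lift of $\Phi$ is the strip
$$\Orb=\{(s,u)\in\Real^2\mid s<u<s+1\}.$$
The stable and unstable leaves are the level sets of $s$ and $u$. Let $L=\Real$ be the stable leaf space, with coordinate $s$.

Let $c\in\Orb$ be the lift of the core orbit whose stabilizer is $\langle\kappa\rangle$, and put $V=Gc$. The set $V$ is closed and discrete. No two of its points lie on a common leaf, and $s(V)$ is dense in $L$. The stabilizer of $s(c)$ is also $\langle\kappa\rangle$. Since $\psi$ has negative eigenvalues and $q$ is odd, $\kappa$ reverses the orientation of $L$. The element $\kappa^2$ preserves the four half-leaves at $c$ and fixes no point of them other than $c$. It contracts one opposite pair and expands the other.

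A \emph{rectangle} is a product of compact intervals contained in $\Orb$. Two points of $V$ are \emph{neighbors} if they are opposite corners of a rectangle containing no other point of $V$. The next lemma lists the edges of the veering triangulation of $X$ \cite{Ag,Gu}. We include a direct proof.

\begin{lem}\label{lem:edge}
Every neighbor of $c$ has the form $\kappa^ihc$ with $h\in\{a^{\pm1},b^{\pm1}\}$. Each of the four quadrants at $c$ contains a neighbor.
\end{lem}

\begin{pf}
Let $S$ be the metric completion of the universal cover of the flat punctured torus. Call the added points vertices. The group $\pi_1(X)$ acts affinely on $S$, and $\langle m,n\rangle$ is the stabilizer of a vertex $e$. The complement of the vertices is the orbit space of the suspension flow in $\wt X$. So it covers $\Orb\setminus V$, equivariantly and preserving both foliations. The covering extends to the vertices and sends $e$ to $c$. Thus neighbors of $c$ correspond to saddle connections at $e$ which span rectangles containing no other vertex, the sides being parallel to the eigendirections.

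Let $\varphi=(1+\sqrt5)/2$. Identify the homology of the torus with $\Z[\varphi]$ by $\alpha\mapsto1$ and $\beta\mapsto\varphi^2$. Then $\psi$ is multiplication by $-\varphi^{-2}$, and the eigencoordinates of $\xi\in\Z[\varphi]$ are $\xi$ and its conjugate $\xi'$.

If $\xi$ is a unit, the rectangle spanned by $0$ and $\xi$ contains no other lattice point, since such a point would have norm of absolute value less than $1$. The units $\pm1,\pm\varphi$ lie in the four different quadrants, which proves the second assertion.

If $\xi\ne0$ is not a unit, then $|\xi\xi'|\ge4$. After multiplying by a unit we may assume that $\xi'>0$ and $1<\xi<\varphi^2$. Then $\xi'>1$, so the rectangle contains the lattice point $1$.

So we need only consider saddle connections whose vector is a unit $\pm\varphi^k$. Up to $\pi_1(X)$ there are two of them, with vectors $\pm1$ and $\pm\varphi$. The points $e$, $\alpha^{-1}e$, $\beta^{-1}e$ and $\alpha^{-1}\beta^{-1}e=\beta^{-1}\alpha^{-1}e$ are the corners of a fundamental parallelogram. Its side $\{e,\alpha^{-1}e\}$ has vector $\pm1$. Its diagonal $\{\alpha^{-1}e,\beta^{-1}e\}$ has vector $\pm(\varphi^2-1)=\pm\varphi$. By (\ref{eqn:ab}), these are translates of $\{e,ae\}$ and $\{e,be\}$. The first assertion follows.
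\end{pf}

\begin{lem}\label{lem:path}
Let $x,y\in V$ with $s(x)<s(y)$. There is a sequence $x=x_0,\dots,x_k=y$ in $V$ along which $s$ is strictly increasing and consecutive terms are neighbors.
\end{lem}

\begin{pf}
If $x$ and $y$ are opposite corners of a rectangle, list the finitely many points of $V$ in it by increasing $s$. This is the required sequence.

In general we may assume $s(y)<s(x)+1$, because $s(V)$ is dense. Take a neighbor of $x$ in the quadrant $s>s(x)$, $u>u(x)$, and apply powers of the stabilizer of $x$. This gives neighbors $z$ of $x$ with $s(z)$ decreasing to $s(x)$ and $u(z)$ increasing to $s(x)+1$. In the same way, $y$ has neighbors $z'$ with $s(z')$ increasing to $s(y)$ and $u(z')$ decreasing to $s(y)$. So we can arrange that
$$s(x)<s(z)<s(z')<s(y)\qquad\text{and}\qquad u(z')<u(z).$$
Then $s(z')<u(z')<u(z)<s(z)+1$, so $[s(z),s(z')]\times[u(z'),u(z)]$ lies in $\Orb$. Now apply the first case to $z$ and $z'$.
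\end{pf}

%------------------------------------------------------------------
\section{Fixed points of $\kappa$}\label{sec:fix}

Call an action of $G$ on a tree \emph{standard at $o$} if $\kappa$ fixes the point $o$ and exchanges two directions $D\ne D'$ at $o$, and
$$ao,\ a^{-1}o,\ b^{-1}o\in D,\qquad bo\in D'.$$
This section is devoted to the following result.

\begin{prop}\label{prop:standard}
Let $G$ act on a tree $T$ without a fixed point. Suppose some $v\in\overline T$ is fixed by $\kappa$ but not by $G$. Then the action, or its composition with $\iota$, is standard at some point of $T$.
\end{prop}

Write $x<y$ if $x\in[v,y]$ and $x\ne y$. This is a partial order on $\overline T$, preserved by $\kappa$. It is linear on each segment $[v,z]$.

Let $(a,m,n)$ be an $r$-triple in $G$ with $m,n\in\langle\kappa\rangle$. Put $w=gv$. By (\ref{eqn:rel}) and (\ref{eqn:more}),
\begin{equation}\label{eqn:w}
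w=bnav=ambv,\qquad aw=n^{-1}a^{-1}v=bmbv .
\end{equation}
Consider the two quadruples
$$\Delta_1=(v,av,bv,w),\qquad \Delta_2=(v,aw,bv,av).$$
Say that a quadruple has \emph{type} $A$, $B$ or $C$ if it splits with its first point paired with the second, third or fourth, respectively. Say that it has type $0$ if it does not split. The type of the triple is the ordered pair of the types of $\Delta_1$ and $\Delta_2$.

\begin{lem}\label{lem:types}
Passing to $(a^{-1},m^{-1},n^{-1})$ interchanges the two entries of the type. Passing to $(a_*,m_*,n)$ interchanges the two entries and also exchanges the letters $A$ and $B$.
\end{lem}

\begin{pf}
By (\ref{eqn:w}), the two quadruples for $(a^{-1},m^{-1},n^{-1})$ are
$$b^{-1}(bv,av,v,aw)\qquad\text{and}\qquad b^{-1}(bv,w,v,av).$$
For $(a_*,m_*,n)$ we have $a_*v=bv$, $b_*v=aw$ and $(b_*m_*)^{-1}v=av$. So its quadruples are
$$(v,bv,aw,av)\qquad\text{and}\qquad bm(w,av,bv,v).$$
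Compare the splittings with those of $\Delta_2$ and $\Delta_1$.
\end{pf}

We now go once around the segment $[v,av]$. With indices modulo $6$, put
$$u_1=bv,\quad u_2=w,\quad u_3=a^{-1}v,\quad u_4=mbv,\quad u_5=anbv,\quad u_6=aw,$$
and let $x_i=\med(v,av,u_i)$. Each quadruple $(v,av,u_i,u_{i+1})$ is a translate of a reordering of $\Delta_1$ or $\Delta_2$, by (\ref{eqn:rel}), (\ref{eqn:more}) and (\ref{eqn:w}). So the type of that $\Delta_j$ determines how $x_i$ compares with $x_{i+1}$, as in the following table. For type $0$ we always have $x_i=x_{i+1}$.
$$
\begin{array}{c|l|c|ccc}
i&(v,av,u_i,u_{i+1})&&A&B&C\\ \hline
1&(v,av,bv,w)&\Delta_1&x_1=x_2&x_1<x_2&x_1>x_2\\
2&a^{-1}(av,bv,aw,v)&\Delta_2&x_2=x_3&x_2<x_3&x_2>x_3\\
3&a^{-1}(av,bv,v,w)&\Delta_1&x_3<x_4&x_3>x_4&x_3=x_4\\
4&an(aw,v,av,bv)&\Delta_2&x_4=x_5&x_4<x_5&x_4>x_5\\
5&(bn)^{-1}(bv,w,v,av)&\Delta_1&x_5=x_6&x_5<x_6&x_5>x_6\\
6&(v,av,aw,bv)&\Delta_2&x_6<x_1&x_6>x_1&x_6=x_1
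\end{array}
$$

\begin{lem}\label{lem:cases}
The type is $(0,0)$, or it consists of two different letters among $A,B,C$.
\end{lem}

\begin{pf}
A quadruple of type $A$ contributes only weak increases to the cyclic sequence $(x_i)$, one of them strict. A quadruple of type $C$ contributes only weak decreases, two of them strict. So if $B$ does not occur, the type is $(0,0)$, $(A,C)$ or $(C,A)$. Apply this to $(a_*,m_*,n)$. By Lemma \ref{lem:types}, if $A$ does not occur, the type is $(0,0)$, $(B,C)$ or $(C,B)$. The only other possibility is that both $A$ and $B$ occur.
\end{pf}

By symmetry it will suffice to consider the case where $\Delta_2$ has type $B$ or $0$. Assume this, and put $y=x_1=\med(v,av,bv)$. Then
$$\med(v,bv,aw)=y,\qquad x_6=\med(av,aw,bv)=ax_2 .$$
Rows 2 and 4 of the table now give
\begin{equation}\label{eqn:x}
x_3=a^{-1}y,\qquad x_4=anx_6=anax_2,\qquad x_5=any .
\end{equation}
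Row 3 shows that $\med(av,bv,w)=ax_4=bnax_2$. Also $g(v,bv,aw)=(w,v,bv)$. So
\begin{equation}\label{eqn:faces}
\med(av,bv,w)=gn^{-1}x_2,\qquad \med(v,bv,w)=gy .
\end{equation}

\begin{lem}\label{lem:00}
If the type is $(0,0)$, then $a$, $m$ and $n$ fix $y$.
\end{lem}

\begin{pf}
All the $x_i$ equal $y$, so $ay=y$ by (\ref{eqn:x}). Both medians in (\ref{eqn:faces}) equal $y$, so $g$ and $n$ fix $y$. Hence so does $m$.
\end{pf}

The next lemma is the only place where the size of $q$ matters.

\begin{lem}\label{lem:CB}
If $r\ge1$ or $r\le-2$, the type is not $(C,B)$.
\end{lem}

\begin{pf}
Suppose it is, and put $x=x_2$. Since $\Delta_1$ has type $C$, (\ref{eqn:faces}) gives
$$x=gy,\qquad gn^{-1}x=y .$$
Now $gn^{-1}=amg^{-1}$ by (\ref{eqn:more}), so $amy=y$. Therefore
\begin{equation}\label{eqn:CB1}
x_3=my,\qquad n^{-1}x=bmy=ay,\qquad amx=ab^{-1}y=my .
\end{equation}
Also $anx_6=x_4=x_3=a^{-1}y$, so $x_6=n^{-1}b^{-1}y=n^{-1}mx$. The table gives $x_2<x_1<x_6$ and $x_2<x_3$, that is,
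\begin{equation}\label{eqn:CB2}
x<y<n^{-1}mx,\qquad x<my .
\end{equation}
It also gives $x_6<x_5$, that is, $ax<any$ on $[v,av]$. The element $a$ maps $[v,a^{-1}v]$ onto $[v,av]$ and reverses the order. Hence
\begin{equation}\label{eqn:CB3}
ny<x<y .
\end{equation}

Suppose $r\ge1$. By (\ref{eqn:CB2}) and (\ref{eqn:CB3}),
$$y<n^{-1}mx<n^{-1}m^2y=n^{r-1}y\le y,$$
which is impossible.

Suppose $r\le-2$. The points $y=x_1$ and $my=x_3$ are comparable, and $m^2y=n^ry>y$. So $y<my$. We also have $mx<my$, and $my=\med(v,av,a^{-1}v)$ lies on $[v,a^{-1}v]$. Thus $y$ and $mx$ both lie on $[v,a^{-1}v]$. If $y<mx$, apply $a$ and use (\ref{eqn:CB1}) to get
$$n^{-1}x=ay>amx=my>mx .$$
If instead $mx\le y$, then $mx\le y<n^{-1}x$ by (\ref{eqn:CB3}). In both cases $mnx<x$. It follows that
$$n^{r+2}x=(mn)^2x<x .$$
But $nx<ny<x$ and $r+2\le0$, so $n^{r+2}x\ge x$. This is again a contradiction.
\end{pf}

\begin{lem}\label{lem:AB}
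Suppose the type is $(A,B)$. Then $y$ lies in $T$ and is fixed by $m$ and $n$. There are directions $D\ne D'$ at $y$, preserved by $n$ and exchanged by $m$, such that $ay,a^{-1}y,b^{-1}y\in D$ and $by\in D'$.
\end{lem}

\begin{pf}
Since $\Delta_1$ has type $A$, we have $x_2=y$, and the two medians in (\ref{eqn:faces}) are equal. So $ny=y$. The table gives $x_2<x_3<x_4<x_5$, which by (\ref{eqn:x}) reads
\begin{equation}\label{eqn:AB}
y<a^{-1}y<anay<ay .
\end{equation}
In particular $a^{-1}y$ is not an end, so $y\in T$.

We have $y<x_4$ and $x_4\in[v,mbv]$, so $y\in[v,mbv]$. We also have $y\in[v,bv]$, so $my\in[v,mbv]$. Thus $y$ and $my$ are comparable. Since $m^2=n^r$ fixes $y$, it follows that $my=y$. Hence $anay=mbmy=mby$.

Let $D$ be the direction at $y$ containing the last three points of (\ref{eqn:AB}). Applying $a^{-1}$ to (\ref{eqn:AB}) shows that $b^{-1}y$ and $nay$ lie strictly between $a^{-1}y$ and $y$. So $b^{-1}y\in D$ and $nD=D$. Applying $a$ shows that $y$ lies strictly between $ay$ and $by$. So $by$ lies in a direction $D'\ne D$, and $mD'=D$ because $mby\in D$. As $n$ commutes with $m$, it preserves $D'$ too. Finally $mD=m^2D'=n^rD'=D'$.
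\end{pf}

\begin{pf}[Proof of Proposition \ref{prop:standard}]
Consider the $q$-triple $(a,\kappa^q,\kappa^2)$ of Section \ref{sec:group}.

If its type is $(0,0)$, then $G$ fixes $y$ by Lemma \ref{lem:00}. So $y$ is an end. Being the median of $v,av,bv$, it is then one of these points, and $G$ fixes $v$. This was excluded.

Suppose $C$ occurs in the type. By Lemmas \ref{lem:sym}, \ref{lem:types} and \ref{lem:cases}, there is an $r$-triple of type $(C,B)$ with $r=q\ge5$ or $r=2-q\le-3$. This contradicts Lemma \ref{lem:CB}.

So the type is $(A,B)$ or $(B,A)$. After composing with $\iota$ if necessary, it is $(A,B)$. Since $\kappa=mn^{(1-q)/2}$, Lemma \ref{lem:AB} shows that the action is standard at $y$.
\end{pf}

%------------------------------------------------------------------
\section{Invariant lines}\label{sec:line}

We complete the argument by comparing an arbitrary action with the action on $L$.

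\begin{prop}\label{prop:compare}
Suppose an action of $G$ on a tree $T$, or its composition with $\iota$, is standard at $o$. Then there is a bijection $f:V\to Go$ such that $f(y)$ is an interior point of $[f(x),f(z)]$ whenever $s(x)<s(y)<s(z)$.
\end{prop}

\begin{pf}
The action on $L$ has no fixed point, since $s(c)$ is the only fixed point of $\kappa$ and its stabilizer is cyclic. By Proposition \ref{prop:standard}, this action or its composition with $\iota$ is standard, necessarily at $s(c)$. Composing the action on $T$ with $\iota$ does not change the set $Go$. So we may assume that the same alternative holds for $L$ and for $T$.

Let $D_L,D_L'$ and $D,D'$ be the corresponding pairs of directions. Then $\kappa$ exchanges the members of each pair. For $h\in\{a^{\pm1},b^{\pm1}\}$, the point $ho$ lies in $D$ if $s(hc)\in D_L$, and in $D'$ if $s(hc)\in D_L'$.

Define $f(hc)=ho$ for $h\in G$. For $y=hc$, match the two directions $hD_L,hD_L'$ at $s(y)$ with the directions $hD,hD'$ at $f(y)$. Both definitions are independent of the choice of $h$. By Lemma \ref{lem:edge}, if $z$ is a neighbor of $y$, then $f(z)$ lies in the direction at $f(y)$ matched with the one containing $s(z)$.

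Now let $s(x)<s(y)<s(z)$. By Lemma \ref{lem:path}, there is a sequence of neighbors $x_0,\dots,x_k$ from $x$ through $y$ to $z$ along which $s$ increases. For $0<i<k$, the points $f(x_{i-1})$ and $f(x_{i+1})$ lie in different directions at $f(x_i)$. So the points $f(x_i)$ are distinct and lie in order on $[f(x),f(z)]$. In particular $f$ is injective.
\end{pf}

\begin{pf}[Proof of Theorem \ref{thm:tree}]
Let $G$ act on $T$ without a fixed point. Suppose first that $G$ fixes every point of $\overline T$ which is fixed by $\kappa$. Then $\kappa$ has no fixed point in $T$. By Lemma \ref{lem:axis} it translates along a line. The group $G$ fixes both ends of this line, and so preserves it. If $T$ were simplicial, $G$ would act on the line by translations and would surject onto $\Z$. This contradicts (\ref{eqn:H1}).

Otherwise Propositions \ref{prop:standard} and \ref{prop:compare} apply. The union of the segments between points of $Go$ is then an invariant line. Since $s(V)$ is dense, each of these segments contains infinitely many points of $Go$. This cannot happen for an orbit in a simplicial tree.
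\end{pf}

\begin{pf}[Proof of the Main Theorem]
The manifolds are distinct by (\ref{eqn:H1}). Each carries the Anosov flow of Lemma \ref{lem:flow}, whose weak stable foliation is taut. In particular $M_q$ is irreducible and $G$ is infinite. By Theorem \ref{thm:tree}, $M_q$ is not Haken.

By geometrization, $M_q$ is either hyperbolic or Seifert fibered over a sphere with three cone points. In the second case $G$ has a nontrivial central element. This element fixes $s(c)$, the unique fixed point of $\kappa$ in $L$, so it is a power of $\kappa$. Being central, it fixes all of the dense set $s(V)$. But no nontrivial power of $\kappa$ acts trivially on $L$. So $M_q$ is hyperbolic.

Let $\lambda$ be an essential lamination. By Proposition \ref{prop:minimal}, $G$ has no fixed point in $T_\lambda$. By Theorem \ref{thm:tree} it preserves a line, and by Proposition \ref{prop:minimal} this line is all of $T_\lambda$. So among any three leaves of $\wt\lambda$, one separates the other two.

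Let $N$ be a closed complementary region of $\lambda$, and $\wt N$ a lift. No boundary leaf of $\wt N$ separates two others, so there are at most two. There are at least two by Lemma \ref{lem:side}. It is standard that $N$ is then an $I$-bundle, and we recall why. The region $N$ is the union of a compact connected manifold $W$ and an $I$-bundle, meeting in vertical annuli. We may take these annuli to be essential, unless $N$ is a product over a plane. Each lifted $I$-fiber joins the two boundary leaves of $\wt N$, so a lift of $W$ meets each of these leaves in a connected set. Hence $W\cap\partial N$ either has two components, each carrying $\pi_1(W)$, or has one component, carrying a subgroup of index two. By \cite[Chapter 10]{He}, the $I$-bundle structure extends over $W$. So $\lambda$ is not genuine.

Finally, suppose some leaf $F$ of $\wt\lambda$ is quasigeodesic. Its limit set is a circle, so one side $H$ of $F$ lies in a half-space of $\mathbb H^3$. Since $G$ is cocompact, it contains three elements moving this half-space to sets with pairwise disjoint closures. None of the three corresponding translates of $F$ separates the other two, a contradiction.
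\end{pf}

\begin{pf}[Proof of Corollary \ref{cor:flow}]
If a pseudo-Anosov flow has a singular orbit, splitting its stable foliation along the singular leaves gives a genuine lamination. So a pseudo-Anosov flow on $M_q$ has no singular orbit.

Suppose its lifted stable foliation had two non-separated leaves. Together with a third leaf close to both, they would form a triple in which no leaf separates the other two. The Main Theorem excludes this, so the flow is $\Real$-covered. It is not a suspension, by (\ref{eqn:H1}), and therefore it is skew \cite{Ba,F1}.

A skew flow has perfect fits, and on a hyperbolic manifold it is not quasigeodesic \cite{F1}. A closed hyperbolic 3-manifold with a quasigeodesic flow also has a quasigeodesic pseudo-Anosov flow \cite[Theorem 1.1]{FL}. Hence $M_q$ has no quasigeodesic flow.
\end{pf}

%------------------------------------------------------------------
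\begin{thebibliography}{ABM}

\bibitem[Ag]{Ag} I. Agol, \emph{Ideal triangulations of pseudo-Anosov mapping tori}, Contemp. Math. 560 (2011), 1--17.

\bibitem[ABM]{ABM} M. Asaoka, C. Bonatti and T. Marty, \emph{Oriented Birkhoff sections of Anosov flows}, arXiv:2212.06483.

\bibitem[Ba]{Ba} T. Barbot, \emph{Caract\'erisation des flots d'Anosov en dimension 3 par leurs feuilletages faibles}, Ergodic Theory Dynam. Systems 15 (1995), 247--270.

\bibitem[BM]{BM} T. Barthelm\'e and K. Mann, \emph{Pseudo-Anosov flows: a plane approach}, arXiv:2509.15375.

\bibitem[Bo]{Bo} B. Bowditch, \emph{Treelike structures arising from continua and convergence groups}, Mem. Amer. Math. Soc. 139 (1999), no. 662.

\bibitem[C1]{C1} D. Calegari, \emph{The geometry of $\Real$-covered foliations}, Geom. Topol. 4 (2000), 457--515.

\bibitem[C2]{C2} D. Calegari, \emph{Problems in foliations and laminations of 3-manifolds}, Proc. Sympos. Pure Math. 71 (2003), 297--335; arXiv:math/0209081.

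\bibitem[C3]{C3} D. Calegari, \emph{Promoting essential laminations}, Invent. Math. 166 (2006), 583--643.

\bibitem[C4]{C4} D. Calegari, \emph{Universal circles for quasigeodesic flows}, Geom. Topol. 10 (2006), 2271--2298.

\bibitem[CD]{CD} D. Calegari and N. Dunfield, \emph{Laminations and groups of homeomorphisms of the circle}, Invent. Math. 152 (2003), 149--204.

\bibitem[F1]{F1} S. Fenley, \emph{Anosov flows in 3-manifolds}, Ann. of Math. 139 (1994), 79--115.

\bibitem[F2]{F2} S. Fenley, \emph{Foliations, topology and geometry of 3-manifolds: $\Real$-covered foliations and transverse pseudo-Anosov flows}, Comment. Math. Helv. 77 (2002), 415--490.

\bibitem[F3]{F3} S. Fenley, \emph{Laminar free hyperbolic 3-manifolds}, Comment. Math. Helv. 82 (2007), 247--321; arXiv:math/0210482.

\bibitem[FH]{FH} W. Floyd and A. Hatcher, \emph{Incompressible surfaces in punctured-torus bundles}, Topology Appl. 13 (1982), 263--282.

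\bibitem[FL]{FL} S. Frankel and M. Landry, \emph{From quasigeodesic to pseudo-Anosov flows}, arXiv:2510.02217.

\bibitem[Fr]{Fr} D. Fried, \emph{Transitive Anosov flows and pseudo-Anosov maps}, Topology 22 (1983), 299--303.

\bibitem[GK]{GK} D. Gabai and W. Kazez, \emph{Group negative curvature for 3-manifolds with genuine laminations}, Geom. Topol. 2 (1998), 65--77.

\bibitem[GO]{GO} D. Gabai and U. Oertel, \emph{Essential laminations in 3-manifolds}, Ann. of Math. 130 (1989), 41--73.

\bibitem[Gu]{Gu} F. Gu\'eritaud, \emph{Veering triangulations and Cannon--Thurston maps}, J. Topol. 9 (2016), 957--983.

\bibitem[Ha]{Ha} A. Hatcher, \emph{Some examples of essential laminations in 3-manifolds}, Ann. Inst. Fourier 42 (1992), 313--325.

\bibitem[He]{He} J. Hempel, \emph{3-manifolds}, Ann. of Math. Studies 86, Princeton University Press, 1976.

\bibitem[J]{J} J. Jun, \emph{$(-2,3,7)$-pretzel knot and Reebless foliation}, arXiv:math/0303328.

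\bibitem[RSS]{RSS} R. Roberts, J. Shareshian and M. Stein, \emph{Infinitely many hyperbolic 3-manifolds which contain no Reebless foliation}, J. Amer. Math. Soc. 16 (2003), 639--679.

\bibitem[Sh]{Sh} M. Shannon, \emph{Hyperbolic models of transitive topological Anosov flows in dimension three}, arXiv:2108.12000.

\bibitem[To]{To} J. Tollefson, \emph{Normal surface Q-theory}, Pacific J. Math. 183 (1998), 359--374.

\end{thebibliography}

\end{document}
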